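# The critical exponent for the sign of the Jacobian, and the Sobolev closure of diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hajłasz asked in 2001 whether the Jacobian of a $W^{1,p}$ homeomorphism in $\mathbb R^n$ can change sign. We settle the remaining case $p=\lfloor n/2\rfloor$, $n\ge4$. The answer is no for $n=4$ and yes for every $n\ge5$. Whenever a change of sign is possible, we also determine the strong closures of diffeomorphisms and of homeomorphisms in $W^{1,p}$, and their weak closure if $p>1$. In this range the sign of the Jacobian is the only obstruction to approximating a Sobolev homeomorphism in norm by diffeomorphisms.

## 1. Introduction

Hajłasz and Zhou [HZ] used thin tentacles of small energy to show that a $k$-sphere embedded in the critical class $W^{1,k}$ can pass through an arbitrary Cantor set. This lack of control at the critical exponent is the difficulty in the last open case of a question of Hajłasz: *can the Jacobian $J_f=\det Df$ of a $W^{1,p}$ homeomorphism of a domain in $\mathbb R^n$ take both signs on sets of positive measure?* Such a map cannot be a $W^{1,p}$ limit of diffeomorphisms, so the question is tied to the Ball–Evans approximation problem.

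The best previous results are the following.

- Hencl and Malý [HM] proved that the sign cannot change if $n\le3$ or $p>\lfloor n/2\rfloor$. Hencl and Onninen [HO] extended this to weak limits of homeomorphisms.
- Hencl and Vejnar [HV] (for $p=1$) and Campbell, Hencl and Tengvall [CHT] proved that it can change if $n\ge4$ and $p<\lfloor n/2\rfloor$.
- For $p=\lfloor n/2\rfloor$, Goldstein and Hajłasz [GH2] excluded a change of sign under additional hypotheses, including Sobolev regularity of $f^{-1}$. The general case is listed as open in [GH2, Question 1], [H, Problem 9] and [P].
- Campbell, D'Onofrio and Hencl [CDH] constructed a homeomorphism with identity boundary values and $J_f<0$ a.e., for $n=4$ and $p<3/2$.
- In the plane, the Ball–Evans problem was solved in [IKO, HP], and the closure of diffeomorphisms was described in [IO, DP]. The survey [H] lists the higher-dimensional versions as open.

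Call $(n,p)$ **flexible** if
$$n=4,\ \ 1\le p<2,\qquad\text{or}\qquad n\ge5,\ \ 1\le p\le\lfloor n/2\rfloor .$$

**Theorem A.** *Let $\Omega\subset\mathbb R^4$ be a domain. If sense-preserving homeomorphisms $f_j:\Omega\to f_j(\Omega)\subset\mathbb R^4$ converge weakly in $W^{1,2}_{\rm loc}$ to $f$, then $J_f\ge0$ a.e. In particular, the Jacobian of a $W^{1,2}_{\rm loc}$ homeomorphism in $\mathbb R^4$ does not change sign.*

**Theorem B.** *If $(n,p)$ is flexible, there is a $W^{1,p}$ homeomorphism $f$ of the closed unit ball of $\mathbb R^n$ onto itself that is the identity on the boundary, maps null sets to null sets, and satisfies $J_f<0$ a.e.*

Extending this map by the identity and using [HM], we obtain the complete answer to Hajłasz's question.

**Corollary.** *A $W^{1,p}$ homeomorphism in $\mathbb R^n$ whose Jacobian changes sign exists if and only if $(n,p)$ is flexible.*

These results answer Problems 9 and 10 of [H]. They also answer Problem 3 there, which asks for a Ball–Evans counterexample with some $p\ge\lfloor n/2\rfloor$.

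For the approximation theorem we work in either of two settings.

1. $\Omega=V$ is a bounded convex domain, and $\mathcal A=\{u\in \mathrm{id}+W_0^{1,p}(\Omega,\mathbb R^n):u\in\overline\Omega\text{ a.e.}\}$.
2. $\Omega$ is a bounded Lipschitz domain, $V=\mathbb R^n$, and $\mathcal A=W^{1,p}(\Omega,\mathbb R^n)$.

Let $\mathcal D$ consist of the restrictions to $\Omega$ of the smooth diffeomorphisms of $V$ that are the identity outside a compact set. Define $\mathcal H$ in the same way using $W^{1,p}_{\rm loc}$ homeomorphisms. Call $u$ **essentially injective** if it is injective on $\{J_u\ne0\}$ after a null set is removed.

**Theorem C.** *Let $(n,p)$ be flexible.*

*(a) The closure of $\mathcal D$ in $W^{1,p}(\Omega)$ is the set of essentially injective $u\in\mathcal A$ with $J_u\ge0$ a.e.*

*(b) The closure of $\mathcal H$ in $W^{1,p}(\Omega)$ is the set of essentially injective $u\in\mathcal A$.*

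*(c) If $p>1$, every $u\in\mathcal A$ is the weak $W^{1,p}$ limit of a sequence in $\mathcal D$.*

Thus, in the flexible range, a $W^{1,p}$ homeomorphism of a bounded Lipschitz domain is a norm limit of diffeomorphisms exactly when its Jacobian does not change sign. For $p>1$ the weak and strong closures differ (compare [H, Problems 7 and 8]). Theorem C concerns Sobolev convergence only. We do not claim uniform convergence, and in setting 2 the approximants need not have the same image as $u$.

Section 2 proves Theorem A. Section 3 contains the main step for the other theorems: diffeomorphisms can approximate an arbitrary map on a skeleton of the critical dimension. Sections 4–6 pass from skeleta to domains.

Throughout, diffeomorphisms are $C^\infty$, $\mathbb B$ is the open unit ball, and $|\cdot|$ is the operator norm on matrices. Derivatives on surfaces and faces are tangential.

## 2. Rigidity in dimension four

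As in [HM], we use linking numbers. The new point is to replace a linking circle by a torus and to slice in the target.

The linking number $\operatorname{lk}_n$ of two disjoint cycles in $\mathbb R^n$ depends only on the homology class of each in the complement of the other. It changes sign under a sense-reversing embedding of a ball containing both cycles (see [HM, GH2]).

We also need a slicing formula. Let $c$ be a 1-cycle in $H=\{x_4=t\}\cong\mathbb R^3$. Let $u$ be a smooth map of a closed oriented surface $M'$ into $\mathbb R^4\setminus c$, transverse to $H$. Orient $L=u^{-1}(H)$ as the boundary of $\{u_4\le t\}$. Filling $c$ inside $H$ and counting intersections gives
$$\operatorname{lk}_4(c,uM')=\kappa\operatorname{lk}_3(c,uL)\tag{2.1}$$
with a universal sign $\kappa$.

Consider the torus and the sphere
$$T=\Big\{x_2=0,\ \big(\sqrt{x_1^2+x_4^2}-1\big)^2+x_3^2=\tfrac14\Big\},\qquad S=\{x_3=0,\ |x|=1\}.$$
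They are at distance $1/2$. Orient them and put $M=T\cup S$. The hyperplane $x_4=0$ cuts $S$ in a circle $b$. It cuts $T$ in two circles $a\subset\{x_1>0\}$ and $a'\subset\{x_1<0\}$. Orient these circles as the boundary of $M\cap\{x_4\le0\}$. Then $\operatorname{lk}_4(a,S)=\kappa\operatorname{lk}_3(a,b)=\pm1$. Fix $\eta=10^{-3}$.

**Lemma 2.1.** *There is $\varepsilon_0>0$ with the following property. Let $u:M\to\mathbb R^4$ be smooth with $u(T)\cap u(S)=\emptyset$. Put $\varphi(x)=|u(x)-x|$ and $E=\{\eta<\varphi<10\}$. If*
$$\operatorname{area}\{\varphi>\eta\}+\int_E|Du|^2<\varepsilon_0,\tag{2.2}$$
*then $\operatorname{lk}_4(ua,uS)=\operatorname{lk}_4(a,S)$.*

*Proof.* **Step 1: a good level.** We have $\int_E(1+|Du|)^2\le2\varepsilon_0$. For small $\varepsilon_0$, the coarea formula gives a regular value $t\in(-\eta,\eta)$ of $u_4$ such that $L=\{u_4=t\}$ satisfies
$$\int_{L\cap E}(1+|Du|)\,ds<\eta.\tag{2.3}$$
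Along a unit speed curve, $|\varphi'|\le1+|Du|$. Hence each component of $L$ is of one of three types.

- It is *near* if it contains a point with $\varphi\le2\eta$. Then $\varphi\le3\eta$ on it.
- It is *far* if it contains a point with $\varphi\ge9$. Then $\varphi\ge8$, and so $|u|>6$, on it.
- Otherwise it is *short*, and it lies in $E$. By (2.3), the short components have total length less than $\eta$, and so do their images.

Identify $H=\{x_4=t\}$ with $\mathbb R^3$ by dropping the last coordinate. Near components lie in $\{|x_4|\le4\eta\}$, hence within $5\eta$ of $a$, $a'$ or $b$. Their images lie within $8\eta$ of the same circle.

**Step 2: the near components.** The component of $T\cap\{|x_4|\le1/4\}$ containing $a$ is an annulus. Foliate it smoothly by arcs from $x_4=-1/4$ to $x_4=1/4$. By Fubini's theorem and (2.2), for small $\varepsilon_0$ one of these arcs, $\gamma$, contains a point with $\varphi\le\eta$ and satisfies $\int_{\gamma\cap E}(1+|Du|)<\eta$. Thus $\varphi\le2\eta$ on $\gamma$.

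So $\gamma$ runs from $\{u_4<t\}$ to $\{u_4>t\}$ and meets only near components. Its intersection number with them equals its intersection number with $a$. Therefore the sum of the near components close to $a$ is homologous to $a$ in the annulus, and hence in the part of it where $|x_4|\le4\eta$. By the straight homotopy, its image is homologous to $a$ in the $10\eta$-neighbourhood of $a$ in $H$. The same argument applies to $b\subset S$.

**Step 3: cancellation.** Choose $\rho\in(1/8,1/4)$ so that the boundary of the solid torus
$$N=\{y\in H:\operatorname{dist}(y,a)<\rho\}$$
misses the images of the short components. Then $\partial N$ misses $u(L)$. Write
$$L\cap T=\alpha+\alpha',\qquad L\cap S=\beta+\beta',$$
where $\alpha$ and $\beta$ consist of the components mapped into $N$.

The cycle $\alpha$ consists of the near components close to $a$ and some short ones. The cycle $\beta$ consists of short components only. Loops of length less than $\eta$ in $T$ or in $N$ are contractible there. Thus, in homology,
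$$\alpha\sim a\ \text{ in }T,\qquad u\alpha\sim a\ \text{ in }N,\qquad u\beta\sim0\ \text{ in }N.$$

Since $u\alpha'$ lies outside $N$, we have $\operatorname{lk}_3(u\beta,u\alpha')=0$. On the other hand, $\beta$ bounds in $S$, and $u(S)$ misses $u(T)$. So (2.1) gives
$$\operatorname{lk}_3(u\beta,u\alpha+u\alpha')=\kappa\operatorname{lk}_4(u\beta,uT)=0.$$
Hence $\operatorname{lk}_3(u\alpha,u\beta)=0$.

Since $u\beta'$ lies outside $N$, we have $\operatorname{lk}_3(u\alpha,u\beta')=\operatorname{lk}_3(a,u\beta')$. The images of the far components of $\beta'$ do not link $a$. Neither do the images of its short components, which have diameter less than $\eta$ and distance more than $1/8$ from $a$. By Step 2, $\operatorname{lk}_3(a,u\beta')=\operatorname{lk}_3(a,b)$. Altogether,
$$\operatorname{lk}_4(ua,uS)=\operatorname{lk}_4(u\alpha,uS)=\kappa\operatorname{lk}_3(u\alpha,u\beta+u\beta')=\kappa\operatorname{lk}_3(a,b).\qquad\square$$

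Condition (2.2) involves the energy at only one scale of displacement. This lets us treat weak limits by choosing among many scales. A related use of many scales, in dimension three, appears in [P].

*Proof of Theorem A.* Suppose $J_f<0$ on a set of positive measure. Pass to a subsequence such that $|Df_j|^2dx$ converges weakly to a Radon measure $\mu$. Choose a point $x_0$ of $L^2$-differentiability of $f$ with $J_f(x_0)<0$ and $\mu(\overline B(x_0,r))=O(r^4)$. For $r_i\to0$ and sufficiently large $j_i$, the maps
$$F_i(x)=r_i^{-1}Df(x_0)^{-1}\big(f_{j_i}(x_0+r_ix)-f(x_0)\big)$$
are sense-reversing embeddings of $\mathbb B$. They satisfy $F_i\to\mathrm{id}$ in $L^2$ and $\int_{\mathbb B}|DF_i|^2\le\Lambda$ for some constant $\Lambda$.

Fix $m$ and put $s_l=(\eta/10)^l$ for $1\le l\le m$. Mollify $F_i$ to get smooth maps $\tilde F_i$ on $B(0,3/4)$ with the same convergence and energy bound. Do this so finely that the straight homotopy from $F_i$ to $\tilde F_i$ never identifies two points at distance at least $s_m/2$.

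The $m$ sets $\{\eta s_l<|\tilde F_i-\mathrm{id}|<10s_l\}$ are disjoint. So for some $s=s_l$, the corresponding set carries energy at most $\Lambda/m$. For $|z|<1/2$ put
$$u_z(x)=s^{-1}\big(\tilde F_i(z+sx)-z\big),\qquad x\in M.$$
Then $u_z(T)\cap u_z(S)=\emptyset$ and $\operatorname{lk}_4(u_za,u_zS)=-\operatorname{lk}_4(a,S)$. By Fubini's theorem, the integral over $z$ of the left side of (2.2) is at most
$$\operatorname{area}(M)\Big(\big|\{|\tilde F_i-\mathrm{id}|>\eta s_m\}\big|+\Lambda/m\Big).$$
Take $m$ large and then $i$ large. Some $u_z$ satisfies (2.2), contradicting Lemma 2.1. $\square$

## 3. Flexibility on a skeleton

From now on $(n,p)$ is flexible. Put $k=1$ if $n=4$, and $k=\lfloor n/2\rfloor$ if $n\ge5$. Then $p<k+1$ and $k\le n-2$. If $n\ge5$, then $k\ge2$ and $p\le k$. The equality $n=2k$ occurs only with $k\ge3$.

Let $X$ be a finite union of closed $k$-faces of a cubical grid in $\mathbb R^n$. Let $W^{1,p}(X)$ be the completion of the Lipschitz maps on $X$ in the sum of the Sobolev norms on these faces. In this section $g$ is a smooth embedding of a neighbourhood of $X$ into $\mathbb R^n$. We write $g=(G,g_n)$, where $G=\pi\circ g$ and $\pi$ drops the last coordinate.

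We use the following observation twice.

**(E)** Suppose a diffeomorphism $r_1$ of an open face is joined to $r_0=\mathrm{id}$ by a compactly supported isotopy $r_s$. Then it extends to the diffeomorphism $(x,y)\mapsto(r_{\chi(y)}(x),y)$ of $\mathbb R^n$, where $y$ is the normal variable and $\chi$ is a cutoff with $\chi(0)=1$. The support lies in an arbitrarily thin neighbourhood of a compact subset of the open face.

Our aim is to change one coordinate of $g$ at a time. This is possible whenever the vertical order is preserved.

**Lemma 3.1.** *Let $b:X\to\mathbb R$ be Lipschitz with $|b|\le d$. Assume that*

1. *if $G(x)=G(x')$ and $g_n(x)>g_n(x')$, then $(g_n+b)(x)>(g_n+b)(x')$;*
2. *$G|_X$ is bi-Lipschitz near each point of $\operatorname{supp}b$.*

*Then there are diffeomorphisms $h_j$ of $\mathbb R^n$, supported in the $3d$-neighbourhood of $g(\operatorname{supp}b)$, such that $h_j\circ g\to g+be_n$ in $W^{1,p}(X)$.*

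*Proof.* Put $Y=g(X)$ and $w=(g_n+b)\circ g^{-1}$ on $Y$. For $\Lambda\ge1$ the function
$$N_\Lambda(z)=\Lambda|\pi z|+\max(\Lambda z_n,z_n/\Lambda)$$
is subadditive. We claim that for some $\Lambda$,
$$w(y)-w(y')\le N_\Lambda(y-y')\qquad(y,y'\in Y).$$

Otherwise the inequality fails for $\Lambda=j$ at pairs $(y_j,y_j')$, which converge along a subsequence to some $(y,y')$. Since $w$ is bounded, we get $\pi y=\pi y'$, $y_n\le y_n'$ and $w(y)\ge w(y')$. By assumption 1, $y=y'$. If $y\notin g(\operatorname{supp}b)$, then $w$ is the last coordinate near $y$, and the inequality holds there. If $y\in g(\operatorname{supp}b)$, assumption 2 gives $N_j(y_j-y_j')\ge(cj-1)|y_j-y_j'|$ for some $c>0$, and the inequality holds for large $j$ because $w$ is Lipschitz. This proves the claim.

The function $H_0(y)=\min_{y'\in Y}\big(w(y')+N_\Lambda(y-y')\big)$ extends $w$ and satisfies the same inequality on $\mathbb R^n$. So it is Lipschitz and $\partial_nH_0\ge1/\Lambda$. Let $H$ be the median of $y_n-\psi$, $H_0$ and $y_n+\psi$, where
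$$\psi(y)=\big(d-\tfrac12\operatorname{dist}(y,g(\operatorname{supp}b))\big)^+.$$
Then $H=w$ on $Y$ and $\partial_nH\ge\min(1/\Lambda,1/2)$. Also $H=y_n$ outside the $2d$-neighbourhood of $g(\operatorname{supp}b)$.

Mollify $H$ with an even kernel. The resulting functions, composed with $g$, converge to $g_n+b$ uniformly on $X$ with bounded Lipschitz constants. By Mazur's lemma, suitable convex combinations $H_j$ satisfy $H_j\circ g\to g_n+b$ in $W^{1,p}(X)$. The lower bound on $\partial_n$ persists, so $h_j=(\pi,H_j)$ is a diffeomorphism with the required properties. $\square$

**Lemma 3.2.** *After an arbitrarily $C^1$-small perturbation of $g$, there is a compact, at most countable set $Z\subset\mathbb R^{n-1}$, empty if $n=4$, with the following properties.*

1. *Each fibre of $G|_X$ has at most two points.*
2. *$G|_X$ is locally bi-Lipschitz outside $F=X\cap G^{-1}(Z)$.*
3. *Let $\Gamma$ be the set of $z\notin Z$ with two preimages $x^\pm(z)\in X$, labelled so that $g_n(x^+)>g_n(x^-)$. If $n>2k$, then $\Gamma=\emptyset$. If $n=2k$, then $\Gamma$ is a smooth 1-manifold, and $x^\pm$ embed it onto disjoint submanifolds $\Gamma^\pm$ of the open $k$-faces, closed in $X\setminus F$.*

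We call such a $g$ *generic*.

*Proof.* By the multijet transversality theorem [GG, II.4] we can arrange three things.

First, $G|_X$ has no triple points, because $3k<2(n-1)$.

Second, for any two open faces, $0$ is a regular value of $G(x)-G(x')$ on their product minus the diagonal. So there are no double points if $n=4$. In general, two open faces give at most countably many double points, unless $n=2k$ and both have dimension $k$.

Third, let $\sigma,\tau$ be closed $k$-faces, possibly equal, meeting in a face of dimension $e$. The sum $W$ of their direction spaces has dimension $m\le2k-e$. If $m<n$, the non-injective linear maps $W\to\mathbb R^{n-1}$ form a finite union of manifolds of codimension at least $n-m\ge n-2k+e$. If $m=n$, then $n=2k$ and $e=0$. So we can arrange that
$$\{x\in\sigma\cap\tau:\ DG(x)|_W\text{ is not injective}\}$$
is at most countable, and empty if $n>2k$. Let $F_0$ be the union of these compact sets.

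Near any $x\in X\setminus F_0$, the map $G|_X$ is bi-Lipschitz. Indeed, nearby points $x_1,x_2\in X$ lie in faces $\sigma,\tau$ containing $x$. Hence $x_1-x_2\in W$, and $G(x_1)-G(x_2)=(DG(x)+o(1))(x_1-x_2)$.

If $n>2k$, let $Z$ be the set of all double values. If $n=2k$, let $Z$ consist of $G(F_0)$ and the double values with a preimage in the $(k-1)$-skeleton. By local injectivity, two points with the same image can merge in a limit only at $F_0$. Hence $Z$ is compact and $\Gamma^\pm$ are closed in $X\setminus F$. Near each of its points, $\Gamma$ is the transverse intersection of two embedded $k$-discs in $\mathbb R^{2k-1}$. This gives property 3. $\square$

The next lemma removes the order assumption. It is where the critical exponent is reached.

**Lemma 3.3.** *Let $g$ be generic and let $a$ be a smooth function with $|a|<d$. There are diffeomorphisms $h_j$ of $\mathbb R^n$, supported in the $12d$-neighbourhood of $A=g(X\cap\operatorname{supp}a)$, such that $h_j\circ g\to g+ae_n$ in $W^{1,p}(X)$.*

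*Proof.* If $n=4$, apply Lemma 3.1. Let $n\ge5$. It suffices to treat $p=k$.

**Step 1: tentacles.** Since $k\ge2$, every point of $X$ has smooth cutoffs, equal to $1$ near it, with arbitrarily small $W^{1,k}(X)$ norm. These are the functions that define the tentacles in [HZ, §3]. Choose such cutoffs $\eta_i$ at the points of $F$, with norms of arbitrarily small sum. By compactness, the product of finitely many factors $1-\eta_i$ vanishes near $F$. Multiplying $a$ by this product changes it arbitrarily little in $W^{1,k}(X)$.

We may therefore assume that $a=0$ near $F$. If $n$ is odd, Lemma 3.1 now applies with $b=a$. From here on, $n=2k$ and $k\ge3$.

**Step 2: the curves where the order fails.** Let
$$\Gamma_0=\{z\in\Gamma:(g_n+a)(x^+(z))\le(g_n+a)(x^-(z))\}.$$
For $z\in\Gamma_0$, one of the points $x^\pm(z)$ lies in $\operatorname{supp}a$, and $0<g_n(x^+)-g_n(x^-)<2d$. So $\Gamma_0$ is compact, and both points $g(x^\pm(z))$ lie in the open $2d$-neighbourhood $A'$ of $A$.

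Choose a compact 1-manifold $\Gamma_1$ with $\Gamma_0\subset\Gamma_1\subset\Gamma$ and $g(x^\pm(\Gamma_1))\subset A'$. Parametrize each component by $t\in[0,1]$ or $t\in\mathbb R/\mathbb Z$. Around its upper and lower lifts choose tubular coordinates $(t,y)$, $y\in\mathbb R^{k-1}$, with the same parameter $t$ on both axes. For arcs, extend the tubes slightly past the ends. For circles, the normal bundle is orientable and hence trivial.

We take the tubes disjoint, contained in the open $k$-faces and in $g^{-1}(A')$, and away from $F$. We also require that they meet $\Gamma^+\cup\Gamma^-$ only along their axes.

**Step 3: interlaced tentacles.** Let $N$ be large and even. Put $\varepsilon=1/N$ and $\delta=\varepsilon e^{-N}$. Consider the coordinate balls of radius $\varepsilon$ centred at $(m\varepsilon,0)$, $0\le m\le N$, with $m$ taken modulo $N$ on circles. Use even $m$ in the upper tube and odd $m$ in the lower tube. These open balls are disjoint.

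In each ball, with centred coordinate $\xi$, define
$$r(\xi)=\lambda(|\xi|)\frac{\xi}{|\xi|},\qquad \beta(\xi)=\pm\min\Big(1,\frac1N\log\frac{\varepsilon}{|\xi|}\Big).$$
The sign is $+$ in upper tubes and $-$ in lower tubes. The function $\lambda$ is obtained by slightly rounding the corners of the piecewise linear function through
$$(0,0),\quad(\delta,2\varepsilon/3),\quad(3\varepsilon/4,3\varepsilon/4),\quad(\varepsilon,\varepsilon).$$
Outside the balls put $r=\mathrm{id}$ and $\beta=0$.

We have $|Dr|\le C\varepsilon/\max(|\xi|,\delta)$. So on each ball
$$\int(1+|Dr|^k)\le C\varepsilon^kN=CN^{1-k},\qquad\int|D\beta|^k\le CN^{1-k}.$$
There are $O(N)$ balls. Therefore, with $C$ independent of $N$,
$$\big\|(g+ae_n)\circ r+2d\beta e_n-(g+ae_n)\big\|^k_{W^{1,k}(X)}\le CN^{2-k}.\tag{3.1}$$
This tends to $0$ because $k\ge3$.

Put $b=a+2d\,\beta\circ r^{-1}$. Then $|b|\le3d$, $b=0$ near $F$, and $g(\operatorname{supp}b)\subset A'$. We check the order condition of Lemma 3.1.

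The function $\beta\circ r^{-1}$ is nonnegative on $\Gamma^+$ and nonpositive on $\Gamma^-$. So the order is preserved over $\Gamma\setminus\Gamma_0$. It is preserved over $Z$ because $b=0$ on $F$. Finally, $\beta\circ r^{-1}=\pm1$ on the concentric closed balls of radius $\varepsilon/2$, and every $t$ is within $\varepsilon/2$ of some $m\varepsilon$. Hence for $z\in\Gamma_1$,
$$b(x^+)-b(x^-)\ge a(x^+)-a(x^-)+2d>0.$$

Lemma 3.1 gives diffeomorphisms $h_j$, supported within $11d$ of $A$, with $h_j\circ g\to g+be_n$. Extend $r$ to $\tilde r$ by (E), and extend $g\tilde rg^{-1}$ by the identity. On $X$,
$$h_j\circ(g\tilde rg^{-1})\circ g\ \longrightarrow\ (g+be_n)\circ r=(g+ae_n)\circ r+2d\beta e_n .$$
Now let $N\to\infty$ and use (3.1). $\square$

For $k=2$ the right side of (3.1) does not tend to zero, in agreement with Theorem A.

**Proposition 3.4.** *Let $g_0$ be a smooth embedding and $u$ a smooth map, both from a neighbourhood of $X$ into $\mathbb R^n$. Let $U\subset\mathbb R^n$ be open. Suppose there is a homotopy $u_t:X\to\mathbb R^n$ from $g_0$ to $u$ whose nonconstant tracks all lie in a compact set $T\subset U$. Then $u|_X$ lies in the $W^{1,p}(X)$-closure $\mathcal O$ of the maps $h\circ g_0$, where $h$ ranges over the diffeomorphisms with compact support in $U$.*

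*Proof.* Choose $\chi\in C_c^\infty(U,[0,1])$ equal to $1$ near $T$. Choose $d>0$ and $\omega\in C_c^\infty(U,[0,1])$ equal to $1$ on the $14d$-neighbourhood of $\operatorname{supp}\chi$. We claim that for smooth $a$ with $|a|<d$ and every coordinate vector $e$,
$$v\in\mathcal O\ \Longrightarrow\ v+a\chi(v)e\in\mathcal O.\tag{3.2}$$

This operation is continuous on $W^{1,p}(X)$, so we may take $v=g=h\circ g_0$. We may also take $e=e_n$. Let $g'$ be generic and $C^1$-close to $g$, and put $g''=g+\omega(g)(g'-g)$. On $X$ we have $g''=h'\circ g$, where $h'$ is $C^1$-close to the identity and compactly supported in $U$.

Apply Lemma 3.3 to $g'$ and the function $a\chi(g')$. The resulting $h_j$ are supported within $12d$ of $\operatorname{supp}\chi$. At each point of $X$, either $g''=g'$, or both values lie outside these supports. Thus $h_j\circ g''-g''=h_j\circ g'-g'$, and so $g''+a\chi(g')e\in\mathcal O$. Letting $g'\to g$ proves (3.2).

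Subdivide the homotopy finely at times $t_i$. Approximate each intermediate $u_{t_i}-g_0$ uniformly on $X$ by a smooth map that vanishes wherever $u_{t_i}-g_0$ does. We obtain smooth maps $v_0=g_0,v_1,\dots,v_m=u$ with arbitrarily small successive differences. Moreover, $v_i(x)$ is arbitrarily close to $T$ wherever $v_{i+1}(x)\ne v_i(x)$. Pass from $v_i$ to $v_{i+1}$ one coordinate at a time using (3.2). The factor $\chi$ equals $1$ at every point that moves, so $u\in\mathcal O$. $\square$

## 4. Diffeomorphisms with controlled energy

From now on $C$ depends only on $n$ and $p$. We pass from a skeleton to the whole domain by homogeneous extension, as in the theory of Sobolev maps into manifolds [B, Ha].

**Proposition 4.1.** *Let $U$ be obtained from an open convex set by removing finitely many (possibly no) disjoint closed balls contained in it. Let $g_0:D\to U$ be a diffeomorphism, $S\subset D$ compact, and $\Sigma\subset S$ finite. Let $u:D\setminus\Sigma\to U$ be smooth, and assume that*

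- *$u=g_0$ outside $S$;*
- *$u(S\setminus\Sigma)$ is relatively compact in $U$;*
- *$|Du|=O(1/\operatorname{dist}(\cdot,\Sigma))$ near $\Sigma$.*

*Then there are diffeomorphisms $g_j:D\to U$, equal to $g_0$ outside a fixed compact set $S'\supset S$, with the following properties. On $S'$ they are uniformly bounded, they converge to $u$ in $L^p$, and $|Dg_j|^p$ is equi-integrable. For every measurable $E\subset D$,*
$$\limsup_j\int_E|Dg_j|^p\le C\int_E|Du|^p.\tag{4.1}$$

*Proof.* Choose $U'\Subset U$, of the same type as $U$, containing $g_0(S)$ and the closure of $u(S\setminus\Sigma)$. It has the homotopy type of a wedge of $(n-1)$-spheres, so it is $k$-connected.

Take a grid of small mesh $\varepsilon$. Translate it so that $\Sigma$ has distance at least $c\varepsilon$ from the $(n-1)$-skeleton, with $c>0$ independent of $\varepsilon$. Call a closed face *active* if it meets $g_0^{-1}(\overline{U'})$. Let $X_d$ be the union of all $d$-faces of active $n$-cubes. For small $\varepsilon$, $X_n$ lies in a fixed compact set $S'\subset D$.

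Define $u_\varepsilon=u$ on $X_k$, on the inactive faces, and outside $X_n$. On active faces $\sigma$ of dimension $d=k+1,\dots,n$, define successively $u_\varepsilon=u_\varepsilon\circ\rho_\sigma$. Here $\rho_\sigma$ is the radial projection from the centre of $\sigma$ onto $\partial\sigma$. For $1\le q<d$, polar coordinates give
$$\int_\sigma|\phi\circ\rho_\sigma|^q\le C_q\,\varepsilon\int_{\partial\sigma}|\phi|^q,\qquad\int_\sigma|D(\phi\circ\rho_\sigma)|^q\le C_q\,\varepsilon\int_{\partial\sigma}|D\phi|^q.\tag{4.2}$$

**Claim.** For $k\le d\le n$, the map $u_\varepsilon$ is a $W^{1,p}(X_d)$ limit of diffeomorphisms $D\to U$ that equal $g_0$ on the inactive faces and outside $X_n$.

First let $d=k$. For small $\varepsilon$, both $u$ and $g_0$ map the faces of $X_k$ that meet $S$ into $U'$. Take the constant homotopy on the other faces. Extend it over the faces meeting $S$, with values in $U'$, using $k$-connectedness. Proposition 3.4, applied with $U'$, gives the claim.

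Now let $d>k$, so that $d>p$. On $[-1,1]^d$, the map $x/|x|_\infty$ is a $W^{1,p}$ limit of diffeomorphisms of the kind allowed in (E). To see this, let $\|\cdot\|$ be the $\ell^{2m}$ norm and use $x\mapsto\lambda(\|x\|)x/\|x\|$. Here $\lambda$ is a rounding of the piecewise linear function through $(0,0)$, $(\delta,1-2\delta)$, $(1-\delta,1-\delta)$, continued as the identity. The derivatives are bounded by $C/|x|\in L^p$. Let $\delta\to0$ and then $m\to\infty$, and use dominated convergence.

Let $g$ be a diffeomorphism given by the claim for $d-1$. Precompose it with these maps on all active $d$-faces, extended by (E). The supports can be taken disjoint from one another, from the other $d$-faces, and from all inactive faces. The resulting diffeomorphisms converge to $g\circ\rho_\sigma$ on each active $d$-face $\sigma$. By (4.2), $g\circ\rho_\sigma\to u_\varepsilon$ on $\sigma$ as $g\to u_\varepsilon$ on $X_{d-1}$. This proves the claim.

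On each active cube $Q$ put $m_\varepsilon=\sup_{\partial Q}|Du|$. Iterating (4.2) gives
$$\int_Q|Du_\varepsilon|^q\le C_q\int_Qm_\varepsilon^q\qquad(1\le q<k+1).$$
Put $m_\varepsilon=|Du|$ outside $X_n$. By the position of the grid, the functions $m_\varepsilon$ are bounded on $S'$ by a fixed multiple of $1+1/\operatorname{dist}(\cdot,\Sigma)\in L^q(S')$. Also $m_\varepsilon\to|Du|$ a.e.

Taking $q\in(p,k+1)$ shows that $|Du_\varepsilon|^p$ is equi-integrable on $S'$. Taking $q=p$ and summing over the cubes that meet $E$ gives (4.1) for $u_\varepsilon$ when $E$ is compact. Equi-integrability extends this to measurable $E$. Finally, $u_\varepsilon(Q)\subset u(\partial Q)$ for active $Q$, so $u_\varepsilon\to u$ boundedly a.e. on $S'$.

Choose $\varepsilon_j\to0$, and use the claim to choose $g_j$ with $\|g_j-u_{\varepsilon_j}\|_{W^{1,p}}<1/j$. Uniform boundedness follows from $g_j(S')=g_0(S')$. $\square$

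For the rest of this section and in Section 5, fix the following data: an open convex set $V$, an orientation-preserving diffeomorphism $g_0:D\to V$, and a bounded open set $\Omega\subset D$ with $g_0\in W^{1,p}(\Omega)$. Call a map $D\to V$ **admissible** if it is smooth and equals $g_0$ outside a compact subset of $D$. Admissible maps are proper.

**Proposition 4.2.** *Let $u$ be admissible. Let $K=\bigcup K_i$ be a finite union of compact sets such that $u$ is an orientation-preserving embedding near each $K_i$. Suppose the sets $u(K_i)=\overline{B_i}$ are disjoint closed balls of radius at most $1$. For every $\delta>0$ there is an admissible diffeomorphism $g$, equal to $u$ near $K$, with*
$$\int_{\Omega\setminus K}\big(|Dg|^p+|g-u|^p\big)\le C\int_{\Omega\setminus K}\big(1+|Du|^p\big)+\delta .$$

*Proof.* Choose slightly larger concentric balls $B_i'$ with disjoint closures in $V$. Choose compact sets $K_i'\supset K_i$ that $u$ maps diffeomorphically onto $\overline{B_i'}$. The disc theorem [Hi, Ch. 8, §3] says that two orientation-preserving embeddings of a finite disjoint union of closed $n$-balls into $V$ differ by a compactly supported diffeomorphism of $V$. So there is an admissible diffeomorphism $g_1$ equal to $u$ on every $K_i'$.

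We push the other preimages out of the balls by the averaging argument of Hardt, Kinderlehrer and Lin [HKL]. Say $B_i=B(0,\rho)$. For $|z|<\rho/2$, let $\Pi_z$ be the composition of two maps:

- first, a diffeomorphism supported in $B_i$ that takes $z$ to $0$ and has bi-Lipschitz constant at most $C$;
- then $y\mapsto\lambda(|y|)y/|y|$, where $\lambda$ is smooth, $\lambda(0)>\rho$, $0\le\lambda'\le1$, and $\lambda(s)=s$ from some radius smaller than that of $B_i'$ onwards.

The map $\Pi_z$ is the identity outside a compact subset of $B_i'$, and its values stay away from $\overline{B_i}$. On $B_i'$ we have $|D\Pi_z(y)|\le C\rho/|y-z|$.

Put $W_i=u^{-1}(B_i')\setminus K_i'$. Since $p<n$, averaging over $z$ and Sard's theorem give a regular value $z_i$ of $u$ with
$$\int_{W_i\cap\Omega}|D(\Pi_{z_i}\circ u)|^p\le C\int_{W_i\cap\Omega}|Du|^p.$$
Let $\tilde u=\Pi_{z_i}\circ u$ on $W_i$, and $\tilde u=u$ elsewhere. Since $u(\partial W_i)\subset\partial B_i'$, this map is smooth outside the finite set $\Sigma=\bigcup_i(W_i\cap u^{-1}(z_i))$. Near $\Sigma$ its derivative is $O(1/\operatorname{dist}(\cdot,\Sigma))$. Also $|\tilde u-u|\le C$.

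Proposition 4.1 applies to $\tilde u$ and the diffeomorphism $g_1:D\setminus K\to V\setminus\bigcup\overline{B_i}$. Take $E=\Omega\setminus K$ and $j$ large, and extend $g_j$ by $u$ on $K$. $\square$

## 5. Homeomorphisms with prescribed affine pieces

We first construct a map that equals the identity on most of a cell but is an orientation-reversing embedding near the boundary of that cell.

**Lemma 5.1.** *For every $\delta>0$ there are a compact set $S\supset\overline{\mathbb B}$, open sets $R\subset Q\subset S$, and smooth maps $w,w':\mathbb R^n\to\mathbb R^n$ such that*

1. *$w=\mathrm{id}$ outside $S$, and $w(S)$ lies in the convex hull of $S$;*
2. *$w$ is an orientation-reversing embedding near $\overline Q$, and $w(Q)=\mathbb B$;*
3. *$w'=w$ outside a compact subset of $Q$, $w'(Q)\subset\mathbb B$, and $w'=\mathrm{id}$ on $R$;*
4. *$\int_{S\setminus R}(1+|Dw'|^p)\le\delta|S|$.*

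*Proof.* Let $\lambda$ be smooth, equal to $1$ on $[0,3]$ and to $-1$ on $[4,\infty)$, with exactly one zero, which is simple. Put
$$y(x)=(x_1,\dots,x_{n-1},\lambda(|x|)x_n),\qquad u(x)=|x|\,y(x)/|y(x)|.$$
Then $|u(x)|=|x|$, $u$ is the identity on $3\mathbb B$, and $u$ is a reflection $g_0$ outside $4\mathbb B$. Its only singularities are two nondegenerate zeros of $y$. Proposition 4.1 with $D=U=\mathbb R^n$ gives orientation-reversing diffeomorphisms $g=g_j\to u$.

Fix a small $t>0$. Take cutoffs $\chi\in C_c^\infty((1+2t)\mathbb B)$ and $\zeta\in C_c^\infty(\mathbb B)$, with values in $[0,1]$, equal to $1$ on $(1+t)\mathbb B$ and $(1-t)\mathbb B$ respectively. Define
$$w=x+\chi(g)(g-x),\qquad w'=x+\big(\chi(g)-\zeta(x)\zeta(g)\big)(g-x),$$
$$Q=g^{-1}(\mathbb B),\qquad R=\{\max(|x|,|g|)<1-t\},\qquad S=\{\min(|x|,|g|)\le1+2t\}.$$
Properties 1–3 follow from these formulas and the convexity of $\mathbb B$.

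The sets $S$ are bounded uniformly in $j$. Since $g_j\to u$ in measure, $S\setminus R$ lies in the shell $\{1-2t\le|x|\le1+3t\}$ up to a set whose measure tends to zero. For the same reason, $\mathbf 1_S|g-x|\to0$ boundedly in measure. Moreover,
$$|Dw'|\le(1+|Dg|)\big(C+C_t|g-x|\big).$$
Equi-integrability and (4.1) give $\limsup_j\int_{S\setminus R}(1+|Dw'|^p)\le Ct$. Take $t$ small and then $j$ large. $\square$

An **affine set** for an admissible map $u$ is an open set $P\subset\Omega$ on which $u$ is injective and locally affine. Its **defect** is
$$\Delta(u,P)=\int_{\Omega\setminus P}(1+|Du|^p).$$

**Lemma 5.2.** *Given such $u$ and $P$, and $\delta>0$, there are an admissible diffeomorphism $g$, an admissible map $v$, finitely many balls $B_i$ with disjoint closures in $V$, and open sets $P_i\subset D_i:=g^{-1}(B_i)$ such that*

1. *$\overline{D_i}\subset P$, and $D_i$ and $B_i$ have diameter less than $\delta$;*
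2. *$v=g$ outside a compact subset of $\bigcup D_i$, $v(D_i)\subset B_i$, and $v=u$ on $P_i$;*
3. *$\sum_i\int_{D_i\setminus P_i}(1+|Dv|^p)<\delta$;*
4. *$\int_{\Omega\setminus\bigcup P_i}(1+|Du|^p+|Dv|^p+|v-u|^p)\le C\Delta(u,P)+\delta$.*

*If $J_u>0$ on $P$, one can take $v=g$.*

*Proof.* Choose finitely many disjoint open cubes, compactly contained in $P$, that carry all but an arbitrarily small part of $\int_P(1+|Du|^p)$. On each cube $u$ is an invertible affine map. To the cubes with $J_u<0$ assign the model of Lemma 5.1, with a parameter $\delta'$. To the other cubes assign the trivial model $w=w'=\mathrm{id}$, $R=Q=\mathbb B$, $S=\overline{\mathbb B}$.

Fill all but a fraction $\delta'$ of the image of each cube with finitely many disjoint, small, translated and dilated copies $S_i$ of its model set $S$. This is possible because such copies can fill a fixed fraction of any bounded open set, and one can repeat in the remainder. Let $w_i,w_i',R_i,Q_i,B_i$ be the corresponding copies of $w,w',R,Q,\mathbb B$.

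With $\phi=(u|_P)^{-1}$, put $D_i=\phi(Q_i)$ and $P_i=\phi(R_i)$. Define $\tilde u=w_i\circ u$ and $\tilde v=w_i'\circ u$ on $\phi(S_i)$, and $\tilde u=\tilde v=u$ elsewhere. These maps are admissible because $V$ is convex. They agree outside $\bigcup D_i$, and they differ from $u$ by at most $\max_i\operatorname{diam}S_i$.

The finitely many affine maps were fixed before $\delta'$. So by property 4 of Lemma 5.1, the sum
$$\sum_i\int_{\phi(S_i)\setminus P_i}(1+|Du|^p+|D\tilde v|^p)$$
is arbitrarily small. So is the integral of $1+|Du|^p$ over $P\setminus\bigcup\phi(S_i)$.

Near each $\overline{D_i}$, the map $\tilde u$ is an orientation-preserving embedding, and $\tilde u(D_i)=B_i$. Apply Proposition 4.2 to $\tilde u$ with $K_i=\overline{D_i}$ to obtain $g$. Put $v=\tilde v$ on $\bigcup D_i$ and $v=g$ elsewhere. Properties 1–3 hold by construction. Property 4 follows from the preceding estimates and Proposition 4.2. If all models are trivial, then $v=u$ on $\bigcup D_i$, where also $g=u$. $\square$

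**Proposition 5.3.** *Given an admissible map $u$, an affine set $P$ and $\delta>0$, there are a homeomorphism $f:D\to V$ of class $W^{1,p}_{\rm loc}$, equal to $g_0$ outside a compact set, and a compact set $K\subset P$ with the following properties. We have $f=u$ on $K$, the map $f$ is a local diffeomorphism outside $K$, and*
$$\int_{\Omega\setminus K}\big(1+|Du|^p+|Df|^p+|f-u|^p\big)\le C\Delta(u,P)+\delta.$$

*Proof.* Put $\delta_m=2^{-m}\delta'$. Lemma 5.2 with tolerance $\delta_1$ gives $g_1$, $v_1$ and the first generation of cells $D_i$.

Suppose generation $m$ is constructed. In each of its cells apply Lemma 5.2 with
$$(D,\Omega,V,g_0,u,P)\quad\text{replaced by}\quad(D_i,D_i,B_i,g_m,v_m,P_i).$$
Property 2 makes this legitimate. Use tolerances whose sum is at most $\delta_{m+1}$, and leave the maps unchanged outside the cells. This defines $g_{m+1}$ and $v_{m+1}$.

Let $D^m$ and $P^m$ be the unions of the cells and of the affine sets of generation $m$. Then $\overline{D^{m+1}}\subset P^m\subset D^m$, and $v_m=u$ on $P^m$. Since $C$ depends only on $n$ and $p$, properties 3 and 4 give
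$$|D^m\setminus P^{m+1}|+\|v_{m+1}-v_m\|_{W^{1,p}}^p\le C\delta_m.\tag{5.1}$$

For $l\ge m$, the map $g_l$ equals $g_m$ outside $D^m$ and takes each cell of generation $m$ onto its ball. Therefore
$$|g_l-g_m|\le\delta_m,\qquad|g_l^{-1}-g_m^{-1}|\le\delta_m,\qquad|v_m-g_m|\le\delta_m.$$
So $g_m$ and $v_m$ converge uniformly to the same homeomorphism $f$. By (5.1), $f\in W^{1,p}_{\rm loc}$ and $\|f-v_1\|^p_{W^{1,p}}\le C\delta'$.

Let $K=\bigcap\overline{D^m}=\bigcap P^m$. Then $f=u$ on $K$. Near any other point, $f$ equals some $g_m$. Also $|P^1\setminus K|\le C\delta'$ by (5.1). For small $\delta'$, the required estimate follows from property 4 for $v_1$, the equality $v_1=u$ on $P^1$, and the absolute continuity of $\int(1+|Du|^p)$. $\square$

## 6. Proofs of Theorems B and C

Take $D=V$ and $g_0=\mathrm{id}$, in either setting of Theorem C. The set $\mathcal A$ is closed and contains $\mathcal H$.

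Admissible maps are dense in $\mathcal A$. In setting 2 this follows by extension and mollification. In setting 1, assume $0\in\Omega$ and extend $u$ by the identity. Then mollify $su(x/s)$ with an even kernel of small support, and let $s\uparrow1$.

**Lemma 6.1.** *Let $u\in\mathcal A$ be essentially injective. There are admissible maps $u_j\to u$ in $W^{1,p}(\Omega)$ with affine sets $P_j$ such that $\Delta(u_j,P_j)\to0$. If $s\in\{\pm1\}$ and $sJ_u\ge0$ a.e., one can arrange that $sJ_{u_j}>0$ on $P_j$.*

*Proof.* It suffices to make $\|u_j-u\|_{W^{1,p}}$ and $|\Omega\setminus P_j|$ small.

Choose $\Omega'\Subset\Omega$ of nearly full measure, a cutoff $\theta\in C_c^\infty(\Omega,[0,1])$ equal to $1$ on $\Omega'$, and $c\in V$. Replace $u$ by $u+\tau\theta(c-u)\in\mathcal A$ with $\tau>0$ small. On $\Omega'$ the new map is essentially injective, has the same Jacobian sign, and takes values in the open set $V$.

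By the $C^1$ Lusin theorem for Sobolev maps [EG, §6.6], there are a $C^1$ map $\Phi$ and a compact set $E\subset\Omega'\cap\{J_u\ne0\}$, of nearly full measure in that set, on which $u=\Phi$, $Du=D\Phi$ and $u$ is injective. By compactness and the inverse function theorem, $\Phi$ is injective on a neighbourhood $O$ of $E$.

Fix a small $t>0$, and then a small $\eta>0$. Put $L_x(y)=u(x)+Du(x)(y-x)$. For a.e. $x\in E\cup(\Omega'\cap\{J_u=0\})$, all sufficiently small balls $B=B(x,r)$ satisfy $B\subset\Omega'$, $L_x(\overline B)\subset V$ and
$$\int_B\big(|Du-DL_x|^p+r^{-p}|u-L_x|^p\big)<\eta|B|.\tag{6.1}$$
If $x\in E$, they also satisfy $B\subset O$ and $L_x(\overline B(x,(1-t)r))\subset\Phi(B)$.

By Vitali's theorem, finitely many disjoint such balls $B_i$, of radii $r_i\le1$, cover nearly all of $\Omega$. Let $L_i$ be their affine maps, and let $B_i^*$ be the concentric balls of radii $(1-t)r_i$. For invertible $L_i$, the images $L_i(B_i^*)$ are disjoint.

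Perturb the singular $L_i$ so that they have rank $n-1$ and distinct image hyperplanes. From every $B_i^*$ remove the points that $L_i$ maps into the hyperplane of a singular $L_l$ with $l\ne i$. This removes a relatively closed null set. Choose open sets $P_i'$ of nearly full measure, compactly contained in what remains. The compact sets $L_i(\overline{P_i'})$ are now disjoint.

Perturb the singular $L_i$ once more to make them invertible, with determinant of any prescribed sign. We take the perturbations small enough to preserve disjointness, (6.1), and the inclusions $L_i(\overline{B_i})\subset V$.

Take $\theta_i\in C_c^\infty(B_i,[0,1])$ equal to $1$ on $B_i^*$, with $|D\theta_i|\le C/(tr_i)$. For admissible $u'$, the map
$$\tilde u=u'+\sum_i\theta_i(L_i-u')$$
is admissible and has the affine set $\bigcup P_i'$. By (6.1), if $u'$ is close enough to $u$, then $\|\tilde u-u\|^p_{W^{1,p}}\le Ct^{-p}\eta|\Omega|$. $\square$

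*Proof of Theorem C.* By the area formula for approximately differentiable maps, a Sobolev map $u$ is essentially injective if and only if
$$\int_\Omega\psi(u)\,|J_u|\,dx\le\int_{\mathbb R^n}\psi\,dy\qquad\text{for all }0\le\psi\in C_c(\mathbb R^n).$$
Indeed, after a null set is removed from $\Omega$, this inequality says that almost every value has at most one preimage. Moreover, $J_u=0$ a.e. on the preimage of any null set.

By Fatou's lemma, the inequality passes to strong $W^{1,p}$ limits. So does the condition $J_u\ge0$. This proves necessity in (a) and (b).

For sufficiency in (a), combine Lemma 6.1, with $s=1$, and the last assertion of Lemma 5.2. For sufficiency in (b), combine Lemma 6.1 and Proposition 5.3, noting that $Df=Du_j$ a.e. on $K$.

For (c), take admissible maps $u_j\to u$. Proposition 4.1 with $U=V$ gives $g_j\in\mathcal D$ with
$$\|g_j-u_j\|_{L^p(\Omega)}<1/j,\qquad\int_\Omega|Dg_j|^p\le C\int_\Omega|Du_j|^p+1.$$
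Since $p>1$, the maps $g_j$ converge weakly to $u$. $\square$

*Proof of Theorem B.* Let $\Omega=V=\mathbb B$. The map $x/|x|$ belongs to $\mathcal A$ and has zero Jacobian, so it is essentially injective. Apply Lemma 6.1 with $s=-1$, and then Proposition 5.3. We obtain a $W^{1,p}$ homeomorphism $h$ of $\mathbb B$, equal to the identity near $\partial\mathbb B$, and a compact set $K$ with these properties:

- on $K$, $h$ agrees with a locally affine map of negative determinant;
- outside $K$, $h$ is a local diffeomorphism, necessarily orientation-preserving;
- $\int_{\mathbb B\setminus K}(1+|Dh|^p)\le|\mathbb B|/8$.

In particular, $h$ maps null sets to null sets, $J_h<0$ a.e. on $K$, and $c:=|h(K)|/|\mathbb B|>0$.

We now exhaust the region of positive Jacobian, as in [GH1, CDH]. Start with $f_0=\mathrm{id}$ and $G_0=\mathbb B$. Suppose $f_l$ is a $W^{1,p}$ homeomorphism of $\mathbb B$ that is the identity near the boundary and maps null sets to null sets. Suppose it is an orientation-preserving local diffeomorphism on an open set $G_l$, and that $J_{f_l}<0$ a.e. outside $G_l$. Put $e_l=\int_{G_l}(1+|Df_l|^p)$.

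By Vitali's theorem, choose finitely many disjoint closed balls in $G_l$ such that

- the balls and their images under $f_l$ have diameter less than $2^{-l}$;
- on each ball, $1+|Df_l|^p$ and $J_{f_l}$ vary by a factor of at most $2$;
- the balls carry at least $3/4$ of the integral over $G_l$ of each of these two functions.

Let $h_i$ and $K_i$ be the rescaled copies of $h$ and $K$ in these balls. Put $f_{l+1}=f_l\circ h_i$ on the $i$-th ball and $f_{l+1}=f_l$ elsewhere. Put $G_{l+1}=G_l\setminus\bigcup K_i$. The inductive hypotheses persist, and the chain rule gives
$$e_{l+1}\le\tfrac12e_l,\qquad\int_{\mathbb B}|Df_{l+1}-Df_l|^p\le C_h\,e_l,\qquad|f_{l+1}(G_{l+1})|\le\big(1-\tfrac{3c}8\big)|f_l(G_l)|.$$
Also $|f_{l+1}-f_l|\le2^{-l}$ and $|f_{l+1}^{-1}-f_l^{-1}|\le2^{-l}$.

Hence $f_l$ converges uniformly and in $W^{1,p}$ to a homeomorphism $f$ of $\overline{\mathbb B}$ that fixes the boundary. We have $f=f_l$ outside $G_l$, and $|G_l|\le e_l\to0$. So $J_f<0$ a.e. Finally, if $N$ is a null set, then $f(N)\subset f_l(N)\cup f_l(G_l)$ for every $l$, so $f(N)$ is null. $\square$
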